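\documentclass[11pt, a4paper]{amsart}
\usepackage{amssymb}
\newtheorem{lemm}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}{Theorem}[section]
\numberwithin{equation}{section}

\def\ep{\varepsilon}
\def\R{\mathbb R}
\def\cC{\mathcal C}
\def\cB{\mathcal B}
\def\cM{\mathcal M}
\def\vp{\varphi}

\begin{document}
\title[The De Giorgi problem for the combustion equation]
{A counterexample in dimension eight to the De Giorgi problem for the combustion equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider entire solutions of the equation of flame propagation
$$\Delta u=\beta(u),\quad u>0\quad\mbox{in }\R^N,$$
where $\beta$ is smooth, positive in $(0,1)$, zero in $[1,\infty)$, and
$\beta(0)=0<\beta'(0)$. For every such $\beta$ and every $N\ge8$ we construct
a solution that is not one-dimensional and satisfies
$$u_{x_N}>0,\qquad \lim_{x_N\to-\infty}u=0,\qquad \lim_{x_N\to+\infty}u=+\infty .$$
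For every $N\ge7$ we also construct a global energy minimizer that is not
one-dimensional. By the symmetry theorems of Audrito--Serra and
Engelstein--Fern\'andez-Real--Yu, and the recent determination of the critical
dimension of the one-phase problem, neither dimension can be lowered.
\end{abstract}

\maketitle

\section{Introduction}

The equation
\begin{equation}\label{eq}
\Delta u=\beta(u),\quad u>0\quad\mbox{in }\R^N,
\end{equation}
with $\beta$ a nonnegative bump function, describes the inner structure of a
premixed flame. The rescalings $\ep u(\cdot/\ep)$ of a solution solve the singular
perturbation problem $\Delta u^\ep=\beta_\ep(u^\ep)$, where
$\beta_\ep(s)=\frac1\ep\beta(\frac s\ep)$. When $\int\beta=\frac12$, the limit
problem as $\ep\to0$ is
\begin{equation}\label{fbp}
\Delta v=0\ \mbox{ in }\{v>0\},\qquad |\nabla v|=1\ \mbox{ on }\partial\{v>0\}.
\end{equation}
See \cite{BCN,CLW,CS,CV,LW}. Thus \eqref{eq} is to \eqref{fbp} what the
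Allen--Cahn equation is to minimal surfaces.

This analogy leads to two questions. The first, raised by Fern\'andez-Real and
Ros-Oton \cite{FR}, is to find the dimensions in which energy minimizing
solutions of \eqref{eq} are one-dimensional, that is, functions of a single linear
variable. The second is the counterpart of the conjecture of De Giorgi
\cite[Problem 1.6]{EFY}. It asks the same for solutions that are monotone in one
direction, and in particular for those satisfying
\begin{equation}\label{dg}
u_{x_N}>0,\qquad \lim_{x_N\to-\infty}u=0,\qquad \lim_{x_N\to+\infty}u=+\infty ,
\end{equation}
where the limits are pointwise.

Let $n^*$ be the largest dimension in which all nonzero minimizing cones of
\eqref{fbp} are flat. Audrito and Serra \cite{AS} proved that minimizers of
\eqref{eq} are one-dimensional if $N\le n^*$. Engelstein, Fern\'andez-Real and Yu
\cite[Corollary 1.7]{EFY} proved the same for solutions satisfying \eqref{dg} if
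$N\le n^*+1$. The bound $n^*\ge4$ was obtained in \cite{CJK,JS}, and the singular
cone of De Silva and Jerison \cite{DJ} gives $n^*\le6$. The recent preprint
\cite{O} shows that $n^*=6$; see also \cite{LZ}.

For the Allen--Cahn equation, del Pino, Kowalczyk and Wei \cite{DKW} built a
monotone counterexample around the entire minimal graph of \cite{BDG}. Nontrivial
minimizers were found by Liu, Wang and Wei \cite{LWW}, using \cite{PW}. For
\eqref{eq} we know of no earlier counterexample to either question, in any
dimension.

\medskip

Here we give counterexamples in all the remaining dimensions. More precisely, for
every $\beta$ as in Subsection \ref{assum} we prove that
\begin{itemize}
\item if $N\ge7$, equation \eqref{eq} has a global minimizer that is not
one-dimensional (Theorem \ref{thm7});
\item if $N\ge8$, it has a global minimizer that satisfies \eqref{dg} and is not
one-dimensional (Theorem \ref{thm8}).
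\end{itemize}
Together with the works just quoted, this shows that minimizers must be
one-dimensional exactly when $N\le6$, and solutions satisfying \eqref{dg} exactly
when $N\le7$. Our proofs do not use \cite{LZ,O}.

\medskip

We do not start from a graph, as is done in \cite{DKW}. We pass instead to the
limit $\ep\to0$, as in \cite{LW}. One step resembles the
scheme by which Lederman and Wolanski \cite{LW} identify the limit of a singular
perturbation problem, and which has its roots in \cite{BCN,CLW}. Gradient bounds
independent of $\ep$ make all rescalings of solutions compact. One rescales at
points where a derivative is almost extremal, and the maximum principle for the
linear equation satisfied by that derivative determines the limit. In \cite{LW}
the extremal quantity is $|\nabla u|$ and the limit is planar. In our case it is a
weighted average of $u_{x_N}$, and the limit is the cone of \cite{DJ} or a leaf of
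the foliation around it \cite{DJS,ESV}. This yields the growth exponent of
$u_{x_N}$, from which the limits in \eqref{dg} follow.

Several other ideas are borrowed. The study of the vertical derivative as a Jacobi
field on a cylindrical cone comes from Simon's work on entire minimal graphs
\cite{S}. Propositions \ref{class} and \ref{liou} are in the spirit of \cite{SS}
and \cite{ES}. The continuity argument of the last section adapts that of Jerison
and Monneau \cite{JM}.

\medskip

The paper is organized in the following way. Section 2 deals with the singular
cone and its foliation. In Section 3 we classify the minimizers of \eqref{fbp} that
will appear as limits, and in Section 4 we let $\ep\to0$ in the linearized
equation. In Section 5 we give a criterion for \eqref{dg} (Theorem \ref{limits}).
The two examples are constructed in Sections 6 and 7. The known results on
minimizers that we need are stated in an appendix.

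\subsection{Assumptions}\label{assum}
The function $\beta\in C^\infty([0,\infty))$ satisfies
\begin{itemize}
\item[i)] $\beta(0)=0$ and $\beta'(0)>0$,
\item[ii)] $\beta>0$ in $(0,1)$ and $\beta=0$ in $[1,\infty)$,
\item[iii)] $\int_0^1\beta=\frac12$.
\end{itemize}
Condition iii) can always be achieved by a dilation of the space variable. We fix
$\theta\in(0,\frac14)$ such that $\beta'>0$ in $[0,2\theta]$. We denote by $g$ the
solution of $g''=\beta(g)$ with $g(T)=T$ for $T\ge1$. It is positive and
increasing, and $g,g'$ are comparable with $e^{\sqrt{\beta'(0)}\,T}$ for $T\le0$.

\subsection{Definition of minimizer}
Let $\Phi(s)=2\int_0^{s^+}\beta$ and
$$J_\ep(u)=\int|\nabla u|^2+\Phi(u/\ep),\qquad J_0(u)=\int|\nabla u|^2+\chi_{\{u>0\}}.$$
A minimizer is a nonnegative $H^1_{\rm loc}$ function whose energy cannot be lowered
by a compactly supported perturbation. It is global if it is defined in the whole
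space. If $\ep>0$, minimizers are smooth and solve $\Delta u=\beta_\ep(u)$.

\subsection{Notation}
\begin{itemize}
\item $x=(x',x_7)\in\R^6\times\R$, $r=|x|$, $t=x_7/r$, and $X=(x,z)\in\R^8$.
Functions of $x$ are also regarded as functions of $X$.
\item $B'_s$ is the ball of $\R^7$ with center $0$ and radius $s$. $B(X,s)$ is a ball
of $\R^8$, and $B_s(z)=B((0,z),s)$.
\item A function is \emph{symmetric} if it depends on $x$ only through $|x'|$ and $|x_7|$.
\item $\cM_\ep(\Omega)$ is the set of symmetric minimizers of $J_\ep$ in
$\Omega\subset\R^8$ that are nondecreasing in $z$, and $\cM_\ep=\cM_\ep(\R^8)$.
\item To \emph{rescale} $u$ by $s$ at $X_0$ is to form $u(X_0+s\,\cdot)/s$. This
changes $\ep$ into $\ep/s$.
\item If $v$ solves \eqref{fbp} and has a smooth free boundary with inner normal
$\nu$, we put $\cB_v\vp=\vp_\nu-v_{\nu\nu}\vp$. A \emph{Jacobi field} of $v$ is a
harmonic function $\vp$ in $\{v>0\}$, smooth up to the free boundary, with
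$\cB_v\vp=0$ there. The derivatives of $v$ are Jacobi fields.
\end{itemize}

\section{The singular cone}

This section contains the facts we need about the cone of De Silva and Jerison. The
main ones are the rate at which the leaves approach it (Proposition \ref{slow}) and
the classification of the symmetric minimizers asymptotic to it (Proposition \ref{class}).

Let $F(\tau)=\sum a_k\tau^k$, where $a_0=1$ and $(2k-1)a_k=(2k-7)a_{k-1}$. Thus
$F=1-5\tau+5\tau^2-\tau^3-\frac17\tau^4-\cdots$, with $-1\le a_k<0$ for $k\ge3$. For
$0\le\tau\le\frac12$,
\begin{equation}\label{F}
2\tau(1-\tau)F'=(1-5\tau)F-1,\qquad 1-5\tau\le F\le(1-\tau)(1-4\tau+\tau^2).
\end{equation}
Hence $F$ decreases up to its first zero $\tau_0=t_0^2$, and
\begin{equation}\label{num}
\tau_0<0.268,\qquad F(2/9)<1/8,\qquad F(1/4)\le3/64 .
\end{equation}
Put $p(\tau)=\tau(1-\tau)^5$ and $\kappa=p(\tau_0)^{-1/2}$. By \eqref{F}, the function
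$$Z=\kappa^{-1}r\,(1-t^2)^{-2}F(t^2)$$
is harmonic in $\{|t|<1\}$, and $|\nabla Z|=1$ on the boundary of
$\cC=\{|t|<t_0\}$. The function $U=Z\chi_{\cC}$ is a global minimizer of $J_0$ in
$\R^7$ \cite{DJ}. We write $\cB=\cB_U$. On $\{t=t_0\}$,
$$\cB\vp=\frac{\sqrt{1-t_0^2}}{r}\Big(\frac{5t_0}{1-t_0^2}\,\vp-\vp_t\Big).$$
The functions
$$w_1=\frac1{r(1-t^2)^2},\qquad w_2=\frac{1+t^2}{r^2(1-t^2)^2},\qquad w_3=\frac{w_2}r$$
are harmonic. We have $\cB w_1>0$, and $\cB w_2<0$ because $\tau_0<1/3$. We fix
$\varsigma>0$ so small that $w=w_2+\varsigma r^{-2}$ satisfies
\begin{equation}\label{w}
\Delta w=-6\varsigma r^{-4},\qquad \cB w\le-c\,r^{-3}.
\end{equation}

Let $\phi_0(t)>0$ be the first eigenfunction of the Laplacian on
$\cC\cap\partial B_1'$ with boundary condition $\cB\phi_0=0$, and write
$\Delta_{S^6}\phi_0=\lambda_0\phi_0$. Green's formula with $w_1$ and $w_2$ gives
$4<\lambda_0<6$. Therefore $\lambda_0=\gamma(5-\gamma)$ with
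$$1<\gamma<2,$$
and $\psi_0=r^{-\gamma}\phi_0$ and $r^{\gamma-5}\phi_0$ are Jacobi fields of $U$.

We describe functions close to $U$ as follows. Suppose that $v$ minimizes $J_0$ in
a region where $r$ is comparable with $R$, and that $|v-U|\ll R$ there. By
Proposition \ref{comp}, in a slightly smaller region $v$ is smoothly close to $U$, up
to its free boundary. Since $\nabla U\ne0$ in $\overline\cC\setminus\{0\}$, the formula
$$v\Big(x-h(x,z)\frac{\nabla U(x)}{|\nabla U(x)|^2},\,z\Big)=U(x),\qquad x\in\overline\cC,$$
defines a small function $h=h_v$, which we call the \emph{graph function} of $v$.
The map $v\mapsto h_v$ preserves order, $h=v-U$ to first order, and $h_z$ is
comparable with $v_z$. Problem \eqref{fbp} becomes a scale invariant nonlinear oblique
problem for $h$, whose linearization at $h=0$ is $\Delta h=0$, $\cB h=0$.
Consequently $h_z$, and the difference of two graph functions, solve linear oblique
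problems whose coefficients are smoothly close to those of $(\Delta,\cB)$ after
rescaling. We apply the Schauder estimates and the Harnack inequality to them, up to
$\partial\cC$.

The following is part of \cite[Theorem 1.1]{DJS}; see also \cite{ESV}.

\begin{theo}\label{djs}
There are global minimizers $\underline U\le U\le\overline U$ of $J_0$ in $\R^7$ with
analytic free boundaries at distance $1$ from the origin. Their rescalings, together
with $U_0=U$, form a continuous increasing family $(U_a)_{a\in\R}$, which contains
every nonzero global minimizer lying on one side of $U$. As $r\to\infty$, each of
$\overline U-U$ and $U-\underline U$ is asymptotic to a positive multiple of either
$r^{-\gamma}\phi_0$ or $r^{\gamma-5}\phi_0$.
\end{theo}

We call the functions $U_a$ \emph{leaves}. They are symmetric, by uniqueness. We need
to know which of the two rates occurs. The use of barriers for this cone is due to
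\cite{DJ} and was refined in \cite{FTW}. We choose barriers that can be checked by hand.

\begin{prop}\label{slow}
Both $\overline U$ and $\underline U$ approach $U$ at the rate $r^{-\gamma}$.
\end{prop}

\begin{proof}
Step 1. For a function $c(\tau)$ let $E_c=1+2(6\tau-1)F+cF^2$. We claim that
\begin{equation}\label{kap}
E_{c_-}\le\kappa^2p\le E_{c_+}\ \mbox{ in }[0,\tau_0],\qquad
c_-=1-\tau+30\tau^2,\quad c_+=1+6\tau+4\tau^2 .
\end{equation}
Equality holds at $\tau_0$. By \eqref{F},
$$\tau(1-\tau)\,p\,(E_c/p)'=F\big[1-\tau+30\tau^2-c+\tau F\,(c+(1-\tau)c')\big].$$
For $c=c_-$ the bracket is $30\tau^2(2-\tau)F\ge0$. For $c=c_+$ it is
$$\tau\big[-7+26\tau+(7+8\tau-4\tau^2)F\big]\le\tau^2(-1-9\tau+53\tau^2-28\tau^3+4\tau^4).$$
The last quartic is convex in $[0,0.268]$ and negative at both endpoints. This proves
\eqref{kap}. Letting $\tau\to0$ in $\kappa^2\le E_{c_+}/p$ we also get $\kappa^2\le18$.

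\smallskip
Step 2. With $\tau=t^2$, consider the harmonic function
$$\underline V=\kappa Z-\tfrac34w_3-\tfrac14|x'|^{-4}
=\frac{r^5F(\tau)-\frac34(1+\tau)r-\frac14}{r^4(1-\tau)^2}.$$
We show that $|\nabla\underline V|>\kappa$ on $\{\underline V=0\}\cap\cC$. On this set
$r\ge1$ and $1\le r^5F\le(1+\tau)r$. If $\tau=0$, then $|\nabla\underline V|=17/4>\kappa$.
If $\tau>0$, put
$$\lambda=\frac{3(1+\tau)r}{3(1+\tau)r+1},\qquad \ell=2\lambda\,\frac{1-\tau}{1+\tau}.$$
Using \eqref{F} we find
$p|\nabla\underline V|^2=\tau(1-\tau)(5-\lambda)^2F^2+\big(1+((5+\ell)\tau-1)F\big)^2$, so
\begin{equation}\label{low}
\frac{p|\nabla\underline V|^2-E_{c_+}}{\tau F}
=2(\ell-1)(1-F)+F\big[(1-\tau)(5-\lambda)^2+\tau(5+\ell)^2-18-4\tau\big].
\end{equation}
The inequality $\ell>1$ is equivalent to $3r(1-3\tau)>1$. It holds for $\tau<2/9$
since $r\ge1$. It holds for the other values since, by \eqref{num} and $r^5F\ge1$, we
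have $r>1.5$ when $\tau\ge2/9$ and $r>1.8$ when $\tau\ge1/4$. Moreover,
$$4(1-\lambda)=(r^5F)^{-1}\ge F^{1/4}(1+\tau)^{-5/4}\ge(1-5\tau)(1-\tfrac54\tau)\ge1-\tfrac{25}4\tau,$$
which gives $(5-\lambda)^2\ge18-14\tau$. The bracket in \eqref{low} is therefore at
least $(1-\tau)(18-14\tau)+32\tau-18\ge0$. So \eqref{low} is positive, and \eqref{kap}
gives the assertion.

\smallskip
Step 3. Let $\xi=\frac12(|x+e_7|+|x-e_7|)$ and $\zeta=\frac12(|x+e_7|-|x-e_7|)$. For
functions $V$ of these spheroidal coordinates,
\begin{align*}
(\xi^2-\zeta^2)\Delta V&=(\xi^2-1)V_{\xi\xi}+6\xi V_\xi+(1-\zeta^2)V_{\zeta\zeta}-6\zeta V_\zeta,\\
(\xi^2-\zeta^2)|\nabla V|^2&=(\xi^2-1)V_\xi^2+(1-\zeta^2)V_\zeta^2 .
\end{align*}
Now let $\tau=\zeta^2$. By separation of variables,
$$\overline V=\frac{\xi F(\tau)-P(\xi)}{(1-\tau)^2},\qquad P(\xi)=\frac{\xi+2}{2(\xi+1)^2},$$
is harmonic in $\{|\zeta|<1\}$. Each term of its expansion at infinity is a symmetric
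homogeneous harmonic function, and so is determined by its values on $\{x_7=0\}$.
There $\xi=\sqrt{1+r^2}$ and $\overline V=r+\frac58r^{-3}+O(r^{-4})$. Hence
$\overline V=\kappa Z+\frac58w_3+O(r^{-4})$ near $\overline\cC$.

We show that $|\nabla\overline V|<\kappa$ on $\{\overline V=0,\ \tau<\tau_0\}$. On this
set $F=P/\xi$. With $y=\xi^{-2}\le1$, it follows that
$$0<-P'<F,\qquad y\le2F+4F^2,\qquad 2\le y/F\le\min\{2+2y,\tfrac83\}.$$
By \eqref{F},
$(1-\tau y)\,p|\nabla\overline V|^2\le4\tau(1-\tau)(1-y)F^2+(1+(5\tau-1)F)^2$. Therefore
$$(1-\tau y)\big(E_{c_-}-p|\nabla\overline V|^2\big)\ge\tau F^2\big[5(1-3\tau)-y\,m(\tau)\big],$$
where $m(\tau)=30\tau^2+3\tau-3+4(6\tau-1)^+$. If $\tau\le2/9$, then $m<1/2$. If
$\tau\ge2/9$, then $m<2.4$ and $y<1/3$ by \eqref{num}. Since $5(1-3\tau)>0.98$, the
bracket is positive, and \eqref{kap} gives the assertion.

\smallskip
Step 4. Replace $\underline V$ and $\overline V$ by their positive parts, extended by
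zero where $\tau\ge\tau_0$. Suppose that $\overline U$ has the rate
$r^{\gamma-5}=o(r^{-3})$, and consider the inequality
$$\kappa U_a<\overline V\quad\mbox{on }\overline{\{U_a>0\}}.$$
Comparing graph functions, we see that it holds outside a ball, uniformly for $a$
bounded above. It holds everywhere when $a$ is very negative, because $U_a$ then
vanishes in a large ball. Let $a$ increase. A first contact cannot occur where
$U_a>0$, by the strong maximum principle. It cannot occur at a regular free boundary
point, by Step 3, nor at the vertex of $U$, since $\overline V(0)>0$. Thus $U_a(0)$ stays
bounded as $a\to\infty$, which is false.

In the same way, if $\underline U$ had the rate $r^{\gamma-5}$, we could decrease $a$
from $0$ and obtain from Step 2 that $\underline V\le\kappa U_a$ for all $a<0$. This is
false as well.
\end{proof}

From now on we parametrize the leaves so that $h_a:=h_{U_a}=a\psi_0+o(r^{-\gamma})$. By
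scaling, $(1+\gamma)a\,\partial_ah_a=h_a-x\cdot\nabla h_a$. The Schauder estimates then give
\begin{equation}\label{leaf}
\partial_ah_a/\psi_0\to1\quad\mbox{as }r^{1+\gamma}/|a|\to\infty .
\end{equation}
The set $\{U_a>0\}$ is connected, since its components are unbounded and it is
connected near infinity. So, by the strong maximum principle and Hopf's lemma, for
$a\neq0$ the Jacobi field $\psi_a=\partial_aU_a$ satisfies
\begin{equation}\label{psia}
\psi_a\ge c_a(1+r)^{-\gamma}\quad\mbox{on }\overline{\{U_a>0\}},\qquad c_a>0.
\end{equation}

\begin{prop}\label{class}
Let $V$ be a symmetric global minimizer of $J_0$ in $\R^7$ with $V-U=o(r)$ at infinity.
Then $V$ is a leaf.
\end{prop}

\begin{proof}
For large $R$, let $[a^-(R),a^+(R)]$ be the smallest interval such that
$U_{a^-}\le V\le U_{a^+}$ in $B_R'$, and let $\omega(R)$ be its length. By Lemma
\ref{order}, these inequalities need only be checked in $B'_R\setminus B'_{R/2}$. Hence
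$\omega(R)=o(R^{1+\gamma})$. If $V$ is not a leaf, $\omega$ is eventually positive, and
there are $R_k\to\infty$ with $\omega(\lambda R_k)\le2\lambda^{1+\gamma}\omega(R_k)$ for
all $\lambda\ge1$. By \eqref{leaf}, a subsequence of
$$R_k^\gamma\,\omega(R_k)^{-1}\,\big(h_V-h_{a^-(R_k)}\big)(R_kx)$$
converges smoothly in $\overline\cC\setminus\{0\}$ to a symmetric Jacobi field $q$ with
$|q|\le C(r^{-\gamma}+r)$.

Expand $q$ in eigenfunctions on the sphere. A symmetric eigenfunction other than
$\phi_0$ vanishes at $t=\pm t_1$ for some $0<t_1<t_0$. Its eigenvalue therefore exceeds
$6$, which is the first Dirichlet eigenvalue of $\cC\cap\partial B'_1$. The
corresponding homogeneous Jacobi fields have degree larger than $1$ or smaller than
$-6$. The bound on $q$ excludes them, and it excludes $r^{\gamma-5}\phi_0$. So
$q=b\psi_0$ for a constant $b$.

By \eqref{leaf}, for large $k$ the function $V$ lies in $B'_{R_k}\setminus B'_{R_k/2}$
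between the leaves with parameters $a^-(R_k)+(b\pm\frac14)\omega(R_k)$. This gives
$\omega(R_k)\le\frac12\omega(R_k)$, a contradiction.
\end{proof}

We end the section with a lemma on the cylinder over the cone.

\begin{lemm}\label{jac}
Let $\vp\ge0$ be a Jacobi field of $U$ in $(\overline\cC\setminus\{0\})\times\R$.
\begin{enumerate}
\item $\vp(\lambda e_1,0)\ge c\lambda^{-\gamma}\vp(e_1,0)$ for $0<\lambda\le1$, with $c>0$
independent of $\vp$.
\item If $\vp\le Cr^{-3}(1+|X|)^k$ for some $C$ and $k$, then $\vp$ is a multiple of $\psi_0$.
\end{enumerate}
\end{lemm}

\begin{proof}
The quotient $j=\vp/\psi_0$ solves
$\mathcal Aj:=\Delta j+2\nabla\log\psi_0\cdot\nabla j=0$, with $j_\nu=0$. Functions of
$(r,z)$ satisfy this boundary condition. On them,
$$\mathcal A=\partial_r^2+(1+m)r^{-1}\partial_r+\partial_z^2,\qquad m=5-2\gamma .$$
In particular $r^{-m}$ and $q=4-z^2+r^2/(2+m)$ are solutions. By the Harnack
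inequality, $j\ge c\,j(e_1,0)$ on $\{r=1,\ |z|\le3\}$. Compare $j$ with
$\frac c5j(e_1,0)q-\delta r^{-m}$ in $\{r\le1,\ |z|\le3\}$ and let $\delta\to0$. We get
\begin{equation}\label{lowj}
j\ge c\,j(e_1,0)\quad\mbox{in }\{r\le1,\ |z|\le1\},
\end{equation}
which proves (1).

For (2) we may assume that $k\ge1$ and, subtracting a constant, that $\inf j=0$. The
rescaled form of \eqref{lowj} shows that $j(Re_1,0)\to0$ as $R\to\infty$. By the Harnack
inequality, $j\to0$ at infinity in $\{r\ge\sigma|z|\}$ for each $\sigma>0$. Let
$b=r^{\gamma-3}(L^2+z^2)^k$. Then
$$\mathcal Ab\le b\Big(-\frac{(3-\gamma)(2-\gamma)}{r^2}+\frac{4k^2}{L^2+z^2}\Big)\le0
\quad\mbox{in }D_L=\{r^2\le\sigma^2(L^2+z^2)\},$$
if $\sigma$ is small, independently of $L$. In $D_L$, the function
$j-\delta b-\delta r^{-m}$ is negative when $|z|$ is large or $r$ is small. Letting
$\delta\to0$, we find that $j$ is bounded in $D_L$ by its supremum on
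$\{r^2=\sigma^2(L^2+z^2)\}$. This supremum tends to $0$ as $L\to\infty$, so $j=0$.
\end{proof}

\section{Limits of monotone minimizers}

We now study the minimizers of $J_0$ in $\R^8$ that stay close to $U$. Closeness is
measured by
$$d(u;z,s)=\frac1s\sup_{B_s(z)}|u-U| .$$

\begin{lemm}\label{rigid}
There is $\eta\in(0,\frac1{100})$ with the following properties.
\begin{enumerate}
\item If $v\in\cM_0(B_1(0))$ and $d(v;0,s)\le\eta$ for all $s\le1$, then $v_z(se_1,0)=0$
for small $s>0$.
\item If $v\in\cM_0$ and $d(v;0,s)\le\eta$ for all $s>0$, then $v=U$.
\item For every $\delta>0$ there is $K(\delta)\ge1$ such that the following holds with
$K=K(\delta)$. If $u\in\cM_\ep(B_{Ks}(z))$, $0\le\ep\le s/K$, and $d(u;z,s')\le\eta$ for
$s/K\le s'\le Ks$, then $d(u;z,s)\le\delta$.
\end{enumerate}
\end{lemm}

\begin{proof}
Fix $\lambda$ with $c\lambda^{-\gamma}>2$ in Lemma \ref{jac}(1). If $\eta$ is small and
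$d(v;0,s)\le\eta$ for $s\le1/\eta$, then $v_z(\lambda e_1,0)\ge2v_z(e_1,0)$. Indeed, along
a sequence of counterexamples with $\eta\to0$, the functions $h_z/v_z(e_1,0)$ would
subconverge to a positive Jacobi field violating that lemma. We iterate this inequality
at the scales $\lambda^is$. Since $v_z$ is bounded, (1) follows.

To prove (2), assume first that $v$ is homogeneous of degree one. If $\eta$ is small,
only one component of $\{v>0\}$ meets $\{r\ge|z|/10\}$. There is no other component,
because a cone strictly smaller than a half-space carries no positive harmonic function
of degree one that vanishes on its boundary. By (1) and the strong maximum principle,
$v_z=0$. A symmetric harmonic function of $x$ of degree one is a multiple of $Z$, so the
free boundary condition gives $v=U$. For a general $v$, this case applies to its blow-ups
at $0$ and to its blow-downs. The Weiss energy is then constant, so $v$ is homogeneous.

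Finally, (3) follows from (2) and Proposition \ref{comp} by contradiction.
\end{proof}

For $u\in\cM_\ep$ we define
$$\rho_u(z)=\inf\{s_0>0:\ d(u;z,s)\le\eta\mbox{ for all }s\ge s_0\},$$
and we define $\rho^*_u(z)$ in the same way with $\eta/2$ in place of $\eta$. By Lemma
\ref{rigid}(3),
\begin{equation}\label{decay}
d(u;z,s)\to0\quad\mbox{as }\frac{s}{\max\{\rho_u(z),\ep\}}\to\infty,
\quad\mbox{uniformly in }u,\ z,\ \ep .
\end{equation}
In particular, if $\rho_u(0)<\infty$, then $u$ is globally Lipschitz and $\rho_u^*$ is
locally bounded. Also, let $u_k\in\cM_{\ep_k}$ converge locally uniformly to $v$, with
$\ep_k\to0$ and $\rho_{u_k}(0)\le1$. Then
\begin{equation}\label{usc}
\limsup_k\rho_{u_k}(z_k)\le\rho_v^*(z)\quad\mbox{whenever }z_k\to z .
\end{equation}
To see this, use the uniform convergence for bounded $s$, and \eqref{decay} at the origin
for large $s$.

\begin{lemm}\label{side}
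Let $v\not\equiv0$ be a global minimizer of $J_0$ in $\R^8$ with $v\ge U$ or $v\le U$.
Assume either that $v$ is homogeneous of degree one, or that $0\in\partial\{v>0\}$ and
$v-U=o(|X|)$ at infinity. Then $v=U$.
\end{lemm}

\begin{proof}
Suppose that $v$ is homogeneous. On the unit sphere, each component of $\{v>0\}$ has the
same first Dirichlet eigenvalue as $\cC\times\R$. None of them lies in $\{U=0\}$, whose
interior has components strictly smaller than half-spaces. So each component contains
$\cC\times\R$ or is contained in it. The first eigenvalue is simple, hence $v$ is a
multiple of $U$, and so $v=U$. In the second case we apply this to the blow-ups at $0$,
and find that the Weiss energy of $v$ is constant.
\end{proof}

The main result of the section is the following Liouville property.

\begin{prop}\label{liou}
Let $v\in\cM_0$ with $\rho_v(0)<\infty$. Assume that
$$\int_{B_s(z)}v_z^2\le Cs^2\quad\mbox{for all }z\in\R\mbox{ and }s>\rho_v^*(z).$$
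Then $v$ is independent of $z$ and is a leaf.
\end{prop}

\begin{proof}
Let $R(z)=K\max\{\rho^*_v(z),1\}$ with $K$ large. By \eqref{decay}, the graph function $h$
is defined near $\{r\ge R(z)\}\times\{z\}$, and it is as small as we wish in scale
invariant norms. The hypothesis and the local estimates for $h_z$ give
\begin{equation}\label{hz}
|h_z|+r|\nabla h_z|\le Cr^{-3}\quad\mbox{for }r\ge R(z).
\end{equation}
So $h(\cdot,z)$ solves the seven-dimensional problem with an error $O(r^{-4})$ in $\cC$ and
an error $O(r^{-3})$ on $\partial\cC$.

Take $z_1<z_2$, and let $R=\max\{R(z_1),R(z_2)\}$ and $q=h(\cdot,z_2)-h(\cdot,z_1)\ge0$.
For $r\ge R$ we have $|\tilde Lq|\le Cr^{-4}$ and $|\tilde\cB q|\le Cr^{-3}$, where
$(\tilde L,\tilde\cB)$ is a linear problem close to $(\Delta,\cB)$. If $K$ is large,
\eqref{w} gives $\tilde Lw\le-cr^{-4}$ and $\tilde\cB w\le-cr^{-3}$. Hence $q/w\le C/c$ at
any maximum point of $q/w$ with $r>R$. Moreover $q\le R$ on $\{r=R\}$, and $q/w\to0$ at
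infinity by \eqref{hz}. Therefore
\begin{equation}\label{diff}
0\le h(x,z_2)-h(x,z_1)\le CR^3r^{-2}\quad\mbox{for }r\ge R,
\end{equation}
with $C$ independent of $z_1$ and $z_2$.

Suppose that $s_k=\rho_v^*(z_k)\to\infty$ for some sequence $z_k$. The rescalings of $v$
by $s_k$ at $(0,z_k)$ subconverge to $V\in\cM_0$ with $\rho_V(0)\le1$ and
$d(V;0,1)=\eta/2$. The hypothesis gives $V_z=0$, so $V$ is a leaf by Proposition
\ref{class}. We use \eqref{diff} for the heights $0$ and $z_k$, together with
$h(\cdot,0)=o(r)$, and obtain $|h_V|\le Cr^{-2}$. Since $\gamma<2$, this forces $V=U$, a
contradiction.

So $\rho_v^*$ is bounded. By \eqref{decay} and Proposition \ref{class}, the limits of $v$
as $z\to\pm\infty$ are leaves. By \eqref{diff} their graph functions differ by
$O(r^{-2})$. Hence they coincide, and the result follows from the monotonicity of $v$.
\end{proof}

\section{Passage to the limit in the linearized equation}

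The linearized equation has a potential of size $\ep^{-2}$. Here we prove that its
solutions do not concentrate on the transition layer, and that their limits are Jacobi fields.

\begin{prop}\label{lin}
Let $u_k$ be minimizers of $J_{\ep_k}$ in an open set $\Omega\subset\R^8$, with
$0<\ep_k\to0$. Assume that $u_k\to v$ locally uniformly and that $v$ has a smooth free
boundary in $\Omega$. Let $\vp_k$ be solutions of
\begin{equation}\label{lineq}
\Delta\vp_k=\beta_{\ep_k}'(u_k)\vp_k
\end{equation}
that are bounded in $L^2_{\rm loc}(\Omega)$. Then there is a Jacobi field $\vp$ of $v$ such
that, for a subsequence, $\vp_k\to\vp\chi_{\{v>0\}}$ strongly in $L^2_{\rm loc}(\Omega)$
and smoothly on compact subsets of $\{v>0\}$.
\end{prop}

We first need a positive solution of \eqref{lineq} near the free boundary.

\begin{lemm}\label{mono}
In the situation of Proposition \ref{lin}, let $X_0$ be a free boundary point of $v$ with
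inner normal $\nu$. There are a ball $B$ centered at $X_0$ and $c>0$ such that, for large
$k$, we have $\partial_\nu u_k>0$ in $B$ and $\partial_\nu u_k\ge c$ in
$B\cap\{u_k\ge\theta\ep_k\}$.
\end{lemm}

\begin{proof}
Suppose that the second assertion fails. Along a subsequence there are $X_k\to X_0$ with
$u_k(X_k)\ge\theta\ep_k$ and $\limsup\partial_\nu u_k(X_k)\le0$. Let $Y_k$ be a point of
$\{u_k=\theta\ep_k\}$ nearest to $X_k$, and let $s_k=|X_k-Y_k|$. By Proposition \ref{comp},
$Y_k\to X_0$. Moreover, given a small $\delta$, there is $R$ such that $u_k$ is
$\delta$-flat in the direction $\nu$ in $B(Y_k,R)$ for large $k$.

We apply Theorem \ref{as}(1) at the radii $R_i=\varrho^iR$, with the flatness parameters
$$\delta_0=\delta,\qquad\delta_{i+1}=\max\big\{\varrho^{1/2}\delta_i,\ 2(\ep_k/R_{i+1})^{1/2}\big\},$$
as long as $R_i\ge4\ep_k/\delta^2$. Then $\sum\delta_i\le C\delta$. So $u_k$ is
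$C\delta$-flat in the fixed direction $\nu$ in $B(Y_k,s)$ for all
$4\ep_k/\delta^2\le s\le R$.

If $s_k/\ep_k\to\infty$, the rescalings of $u_k$ by $s_k$ at $Y_k$ therefore converge to
$(\nu\cdot X)^+$. Since $u_k>\theta\ep_k$ in $B(X_k,s_k)$, flatness also gives
$(X_k-Y_k)/s_k\to\nu$. Hence $\partial_\nu u_k(X_k)\to1$. If $s_k/\ep_k$ is bounded, the
rescalings by $\ep_k$ subconverge in $C^1_{\rm loc}$ to an entire solution. By Theorem
\ref{as}(2) this solution is $g(\nu\cdot X-l)$, and $g'>0$. In both cases we have a
contradiction.

Now take $X_0=0$ and a cube $Q=(-R,R)^8$ on whose closure the second assertion holds. Write
$\ep=\ep_k$. Choose $\mu_1,\mu_2>0$ with $\mu_1^2<\beta'<\mu_2^2$ in $[0,\theta]$, and a
small $\sigma$ with $2\mu_2\sigma<\mu_1(R-\sigma)$. For large $k$ the set
$D=Q\cap\{u_k<\theta\ep\}$ does not meet $B(\sigma\nu,\sigma/2)$, and
$$b(X)=c\,e^{-\mu_2|X-\sigma\nu|/\ep}-C\sum_{i=1}^8\frac{\cosh(\mu_1X_i/\ep)}{\cosh(\mu_1R/\ep)}$$
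is a subsolution of \eqref{lineq} in $D$. If $C$ is large, the uniform gradient bound gives
$b\le\partial_\nu u_k$ on $\partial D$. The potential is positive in $D$, so
$b\le\partial_\nu u_k$ in $D$. Finally, $b>0$ in $B(0,\sigma)$ for large $k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lin}]
On compact subsets of $\{v>0\}$ the $\vp_k$ are eventually harmonic, so they subconverge
smoothly to a harmonic function $\vp$. Let $B$ be as in Lemma \ref{mono}; we shrink it when
necessary. Put $\omega_k=\partial_\nu u_k$ and $q_k=\vp_k/\omega_k$, as in \cite{AmC}. Then
${\rm div}(\omega_k^2\nabla q_k)=0$, and for $\zeta\in C_0^\infty(B)$,
\begin{equation}\label{cacc}
\int\omega_k^2|\nabla q_k|^2\zeta^2\le4\int\vp_k^2|\nabla\zeta|^2\le C .
\end{equation}
Since $\omega_k\to\omega=\partial_\nu v$ in $L^2(B)$, it follows that
$$\limsup_k\int_{\{v<\delta\}}\omega_k^2|\nabla q_k||\nabla\zeta|
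\le C\Big(\int_{B\cap\{0<v<\delta\}}\omega^2\Big)^{1/2}\to0\quad\mbox{as }\delta\to0.$$
Thus $q=\vp/\omega$ belongs to $H^1(B\cap\{v>0\})$, and
$\int_{\{v>0\}}\omega^2\nabla q\cdot\nabla\zeta=0$ for all $\zeta\in C_0^\infty(B)$. So $q$ is
smooth up to the free boundary and satisfies the Neumann condition. As $\omega$ is a Jacobi
field, so is $\vp=q\omega$.

It remains to prove the strong convergence. Take a small cylinder $Q\subset B$ around $X_0$,
with axis $\nu$ and top face in $\{v>0\}$. Each line parallel to $\nu$ meets
$Q\cap\{u_k\ge\theta\ep_k\}$ in a segment $I$ that ends on the top face. On $I$ we have
$c\le\omega_k\le C$, hence $\vp_k^2\le C+C\int_I\omega_k^2|\nabla q_k|^2$. For large $k$, the
length of $I\cap\{v<\delta\}$ is at most $C\delta$. By \eqref{cacc},
\begin{equation}\label{layer}
\limsup_k\int_{Q\cap\{u_k\ge\theta\ep_k\}\cap\{v<\delta\}}\vp_k^2\le C\delta .
\end{equation}
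Next, let $\chi$ be a smooth cutoff equal to $1$ in $[0,\theta]$ and to $0$ in
$[2\theta,\infty)$. Test \eqref{lineq} with $\vp_k\zeta^2\chi(u_k/\ep_k)^2$, where
$\zeta\in C_0^\infty(\Omega)$. Since $\beta'\ge c$ in $[0,2\theta]$ and $|\nabla u_k|\le C$,
$$\int_{\{u_k<\theta\ep_k\}}\vp_k^2\zeta^2\le
C\int_{\{\theta\ep_k\le u_k\le2\theta\ep_k\}}\vp_k^2\zeta^2+C\ep_k^2\int\vp_k^2|\nabla\zeta|^2 .$$
The right hand side tends to zero by \eqref{layer}. This and \eqref{layer} give the strong
convergence.
\end{proof}

\section{Asymptotic behavior of monotone minimizers}

The next theorem says that a monotone minimizer asymptotic to $U$ has the limits in
\eqref{dg}, provided that the scale at which it separates from the cone is large compared
with $\ep$.

\begin{theo}\label{limits}
There is $\ep_0>0$ with the following property. Let $0<\ep\le\ep_0$, and let $u\in\cM_\ep$
satisfy $u_z>0$ and $1\le\rho_u(z)<\infty$ for all $z$. Then, for every $x\in\R^7$,
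$$\lim_{z\to-\infty}u(x,z)=0,\qquad\lim_{z\to+\infty}u(x,z)=+\infty .$$
\end{theo}

Two lemmas are needed for the proof. We call the ball $B=B_s(z)$ \emph{admissible} if
$s\ge\rho_u(z)$. We put
$$M(B)=\frac1{s^2}\int_Bu_z^2,\qquad n(z,s)=u_z(se_1,z),$$
and we write $\Lambda B=B_{\Lambda s}(z)$.

\begin{lemm}\label{doub}
There are $\ep_0\in(0,\frac1{100})$ and $\Lambda>1$ such that, for $u$ as in Theorem
\ref{limits} and every admissible ball $B$, some admissible ball $\tilde B\subset\Lambda B$
satisfies $M(\tilde B)\ge2M(B)$.
\end{lemm}

\begin{proof}
Suppose not. Rescaling the offending balls to $B_1(0)$, we obtain $u_k\in\cM_{\ep_k}$ with
$\ep_k\to0$ and $\rho_{u_k}(0)\le1$, such that
$\vp_k=\partial_zu_k/\|\partial_zu_k\|_{L^2(B_1(0))}$ satisfies
\begin{equation}\label{morrey}
\int_{B_s(z)}\vp_k^2\le2s^2\quad\mbox{for all admissible }B_s(z)\subset B_k(0).
\end{equation}
For a subsequence, $u_k\to v\in\cM_0$. The norms $\|\partial_zu_k\|_{L^2(B_1(0))}$ are
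bounded. By \eqref{usc} and \eqref{morrey}, $v$ satisfies the hypotheses of Proposition
\ref{liou}. So $v=U_a$ for some $a$.

Assume that $a\ne0$. By Proposition \ref{lin}, $\vp_k$ subconverges to a Jacobi field
$\vp\ge0$ of $U_a$ in $\R^8$, with $\|\vp\|_{L^2(B_1(0))}=1$. By \eqref{morrey} and the local
estimates, $\vp\le C(1+r)^{-3}$. In view of \eqref{psia}, the quotient $j=\vp/\psi_a$ is
bounded and tends to zero as $r\to\infty$, uniformly in $z$. Passing to a limit of
translates in $z$, we may assume that $j$ attains its positive supremum. But
${\rm div}(\psi_a^2\nabla j)=0$ and $j_\nu=0$. By the strong maximum principle and Hopf's
lemma $j$ is constant, a contradiction.

Assume that $a=0$. By \eqref{usc}, $\rho_{u_k}\to0$ locally uniformly. We cover
$B_1(0)\cap\{r<\sigma\}$ by $C/\sigma$ balls $B_{2\sigma}(z_i)$, and deduce from
\eqref{morrey} that
\begin{equation}\label{tube}
\limsup_k\int_{B_1(0)\cap\{r<\sigma\}}\vp_k^2\le C\sigma .
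\end{equation}
Proposition \ref{lin}, applied in $\{r>0\}$, now gives a nonzero Jacobi field $\vp$ of $U$
with $0\le\vp\le Cr^{-3}$. This contradicts Lemma \ref{jac}(2).
\end{proof}

\begin{lemm}\label{ratio}
Let $u$ be as in Theorem \ref{limits}, with $\ep_0$ as in Lemma \ref{doub}. Then
$n(z,2s)/n(z,s)\to2^{-\gamma}$ as $s/\rho_u(z)\to\infty$, uniformly in $z$.
\end{lemm}

\begin{proof}
Let $s\ge\rho_u(z)$. The set $\{(s'e_1,z'):s\le s'\le2s,\ |z'-z|\le2s\}$ has a neighborhood
of width $s/10$ in which $u>\ep$, so that $u_z$ is harmonic there. By the Harnack inequality,
\begin{equation}\label{harn}
C_0^{-1}\le n(z',s')/n(z,s)\le C_0\quad\mbox{for }s\le s'\le2s,\ |z'-z|\le2s .
\end{equation}
Let $D(z,s)$ be the supremum of $M$ over the admissible balls contained in $B_s(z)$. Since
$u$ is Lipschitz, $D(z,s)\le Cs^6$. Fix $\delta=2^{-7}C_0^{-2}$. We claim that, for some $K$,
\begin{equation}\label{iter}
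D(z,s)\le\delta D(z,2s)+Ks^6n(z,s)^2\quad\mbox{if }s\ge K\rho_u(z).
\end{equation}

If not, there are rescalings $u_k\to U$ of $u$, with $\ep_k\to0$, and positive multiples
$\vp_k$ of $\partial_zu_k$, such that $\vp_k(e_1,0)\to0$, $D(0,1)=1$ and $D(0,2)\le1/\delta$.
Here $M$ and $D$ are computed with $\vp_k$. Take an admissible ball $B\subset B_1(0)$ with
$M(B)\ge1/2$. If its radius is at most $\Lambda^{-i}$, then $i$ applications of Lemma
\ref{doub} give $2^{i-1}\le D(0,2)$. So the radius is bounded below, and
$\int_{B_1(0)}\vp_k^2\ge c>0$. Estimate \eqref{tube} holds as before. By Proposition
\ref{lin}, $\vp_k$ subconverges to a nonzero, nonnegative harmonic function in the connected
set $(\cC\times\R)\cap B_2(0)$. This function vanishes at $(e_1,0)$, which is impossible. The
claim is proved.

Iterating \eqref{iter} and using \eqref{harn}, we obtain
\begin{equation}\label{Dn}
D(z,s)\le2Ks^6n(z,s)^2\quad\mbox{if }s\ge K\rho_u(z).
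\end{equation}
Now let $s_k/\rho_u(z_k)\to\infty$ and $\vp_k(x,z)=u_z(s_kx,z_k+s_kz)/n(z_k,s_k)$. By
\eqref{Dn} and \eqref{harn}, the quantity $D(0,R)$ computed with $\vp_k$ is bounded by a
fixed polynomial in $R\ge1$. By \eqref{usc} and Proposition \ref{lin}, $\vp_k$ subconverges
to a Jacobi field of $U$ that satisfies the hypothesis of Lemma \ref{jac}(2) and equals $1$
at $(e_1,0)$. It is therefore a multiple of $\psi_0$, and $\vp_k(2e_1,0)\to2^{-\gamma}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{limits}]
By Lemma \ref{ratio} and \eqref{harn}, there are $K$ and $C$ such that
\begin{equation}\label{growth}
C^{-1}\Big(\frac Rs\Big)^{\gamma-\frac14}\le\frac{n(z,s)}{n(z,R)}\le C\Big(\frac Rs\Big)^{\gamma+\frac14}
\quad\mbox{for }K\rho_u(z)\le s\le R .
\end{equation}
Let $u_\pm(x)=\lim_{z\to\pm\infty}u(x,z)$. Suppose that $u_+$ is finite at one point. Then it
is a Lipschitz global minimizer of $J_\ep$. Its blow-downs are homogeneous minimizers of $J_0$
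by Proposition \ref{weiss}, and they lie above $U$. By Lemma \ref{side}, $u_+-U=o(r)$. For
$z\ge0$ we have $u(x,-s)\le u\le u_+(x)$ in $B_s(z)$. Hence $\rho_u$ is bounded in
$[0,\infty)$. Let $s_0=K\sup_{z\ge0}\rho_u(z)$. For $z\ge s_0$, \eqref{growth} and
\eqref{harn} give
$$u_z(s_0e_1,z)\ge c\,z^{\gamma-\frac14}\,n(z,z)\ge c\,z^{\gamma-\frac14}\,n(0,z)\ge c\,z^{-\frac12}.$$
This is not integrable at infinity, a contradiction.

Suppose now that $u_-\not\equiv0$. Its blow-downs are nonzero homogeneous minimizers below
$U$, so $u_--U=o(r)$. As before, $\rho_u$ is bounded in $(-\infty,0]$, and
$u_z(s_0e_1,z)\ge c|z|^{-1/2}$ for some $s_0$ and all $z\le-s_0$. This contradicts $u\ge0$.
\end{proof}

\section{A minimizer in dimension seven}

This section is devoted to the first example.

\begin{theo}\label{thm7}
There is a symmetric global minimizer $W>0$ of $J_1$ in $\R^7$ such that $W-U$ is bounded. In
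particular, for every $N\ge7$ equation \eqref{eq} has a global minimizer that is not
one-dimensional.
\end{theo}

We will trap $W$ between barriers whose distance is of order $r^{-2}$. Fix $t_1$ slightly
larger than $t_0$, and let $\mathcal N=\{|t|<t_1\}$. The functions $(Z+Aw)^+$ below are
extended by zero outside $\mathcal N$. We extend $\beta$ smoothly to negative arguments.

\begin{lemm}\label{barr}
There are $A_0,K>1$ and symmetric functions $P_A(x)$, smooth in $(A,x)$ and defined for
$r\ge K\max\{|A|,A_0\}^{1/3}$, such that
\begin{enumerate}
\item $\partial_AP_A>0$, $|\nabla P_A|\le C$ and $|P_A-(Z+Aw)^+|\le C$;
\item if $A\ge A_0$, then $\Delta P_A<\beta(P_A)$ and $P_A\ge cAr^{-3}$;
\item if $A\le-A_0$, then $\Delta P_A>\beta(P_A)$; moreover $P_A<0$ outside $\mathcal N$ and
wherever $Z+Aw\le-C\log r$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $Lk=k''-\beta'(g)k$. Let $\mathcal S$ be the class of smooth functions of $T$ that vanish
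for $T\ge1$ and which, together with each of their derivatives, are bounded by a polynomial
times $g(T)$. Note that $g''\in\mathcal S$. If $E\in\mathcal S$ and $\int Eg'=0$, then
$$k(T)=-g'(T)\int_T^\infty\frac1{g'(s)^2}\Big(\int_{-\infty}^sEg'\Big)ds$$
belongs to $\mathcal S$ and solves $Lk=E$.

With constants $c_0,c_1$ to be chosen, put
$$T=Z+c_0+c_1w_1+Aw\ \mbox{ in }\mathcal N,\qquad\alpha=Ar^{-3}.$$
Both $|\alpha|$ and $1/r$ are small if $K$ is large. We have
$$\Delta T=-6\varsigma\alpha/r,\qquad \partial_rT=O\big((1+|T|)/r+|\alpha|\big).$$
In $\{T\le2\}$, $|t|$ is close to $t_0$. By homogeneity and the implicit function theorem,
$|\nabla T|^2$ is there a smooth function of $(T-c_0)/r$, $c_1r^{-2}$ and $\alpha$. Writing
$\mathcal R=r^{-3}+|\alpha|/r+\alpha^2$, we get
$$|\nabla T|^2=1+\frac{b_1(T-c_0)}r+\frac{b_2(T-c_0)^2+b_3c_1}{r^2}-b_4\alpha+O\big((1+|T|)^3\mathcal R\big).$$
The constants $b_i$ do not depend on $c_0,c_1$. Moreover $b_3=2r^2\cB w_1>0$ and
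$b_4=-2r^3\cB w>0$. Since $\int g''g'=\frac12$, we can choose first $c_0$ and then $c_1$ so
that the equations
\begin{align*}
Lk_1&=-b_1(T-c_0)g'',\\
Lk_2&=-\big(b_2(T-c_0)^2+b_3c_1\big)g''-b_1(T-c_0)k_1''+\tfrac12\beta''(g)k_1^2
\end{align*}
have solutions $k_1,k_2\in\mathcal S$.

Let $\chi$ be smooth, with $\chi=1$ in $(-\infty,0]$, $\chi''<0$ in $[1,2)$, and $\chi=0$ in
$[2,\infty)$. Then $L\chi\le-c$ near $-\infty$ and in a neighborhood of $[1,\frac32]$, while
$g''\ge c$ in the rest of $(-\infty,\frac32]$. So we can fix $\sigma>0$ such that
\begin{equation}\label{gain}
\sigma L\chi-b_4g''\le-c<0\quad\mbox{in }(-\infty,\tfrac32].
\end{equation}
Let $\zeta(t)$ be an even cutoff, supported in $(-t_1,t_1)$ and equal to $1$ near
$[-t_0,t_0]$. Define
$$P_A=\zeta(t)\Big(g(T)+\frac{k_1(T)}r+\frac{k_2(T)}{r^2}\Big)+\sigma\alpha\chi(T)\ \mbox{ in }\mathcal N,
\qquad P_A=\sigma\alpha\ \mbox{ outside }\mathcal N .$$
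Where $\zeta\ne1$ we have $T\le-cr$, so the cutoff produces errors that are exponentially
small in $r$. We regard the complement of $\mathcal N$ as the set $\{T=-\infty\}$.

In $\{T\le\frac32\}$ the terms of order $r^{-1}$ and $r^{-2}$ cancel, by the choice of $k_1$
and $k_2$. Taylor's formula leaves
$$\Delta P_A-\beta(P_A)=\alpha\,(\sigma L\chi-b_4g'')+O(\mathcal R),\qquad
\mathcal R/|\alpha|=|A|^{-1}+r^{-1}+|\alpha| .$$
In $\{T\ge\frac32\}$ we have $P_A=T+\sigma\alpha\chi(T)>1$ and $\chi''\le0$, so
$$\alpha^{-1}\big(\Delta P_A-\beta(P_A)\big)\le-6\varsigma/r+C\big(|\alpha|/r+r^{-2}\big).$$
By \eqref{gain}, the differential inequalities in (2) and (3) hold if $K$ and $A_0$ are large.

Since $k_i\in\mathcal S$, for $T\le2$ we have $|k_1|/r+|k_2|/r^2\le g/2+Cr^{-4}$, and the same
holds with $k_1',k_2',g'$ in place of $k_1,k_2,g$. This gives the lower bound in (2) and the
sign in (3). It also shows that
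$$\partial_AP_A=\big(\zeta\,(g'+k_1'/r+k_2'/r^2)+\sigma\alpha\chi'\big)w+\sigma\chi r^{-3}$$
is at least $\sigma r^{-3}-Cr^{-4}$ if $T\le0$, and at least $cr^{-2}-Cr^{-3}$ if $T\ge0$. The
other bounds in (1) are immediate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm7}]
For large $R$, let $W_R$ be a symmetric minimizer of $J_1$ in $B'_R$ with boundary values
$(P_{-A_0})^+$. The inequalities
\begin{equation}\label{trap}
P_{-A}\le W_R\le P_A\quad\mbox{in }\{KA^{1/3}\le r\le R\}
\end{equation}
hold for $A=(R/K)^3$. Let $A_R\ge A_0$ be the least number such that they hold for all
$A\in[A_R,(R/K)^3]$. We claim that $A_R$ stays bounded as $R\to\infty$.

Suppose that $\ell=A_R^{1/3}\to\infty$ along a sequence. For $A=A_R$ there is a contact point
$x_R$ in \eqref{trap}. It is not on $\{r=R\}$, since $A_R>A_0$. It is not in the open annulus,
by the strict differential inequalities. So $|x_R|=K\ell$. We may assume that
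$x_R/\ell\to\bar x$ and $R/\ell\to R_\infty\in[K,\infty]$.

The rescalings of $W_R$ by $\ell$ converge to $U$. If $R_\infty<\infty$, this holds uniformly
up to the boundary, because $U$ is the only minimizer with its boundary values. If
$R_\infty=\infty$, the rescalings are locally bounded, by \eqref{trap} and subharmonicity. Any
limit is a symmetric global minimizer that lies between $(Z-w)^+$ and $(Z+w)^+$ for $r\ge K$.
It is a leaf by Proposition \ref{class}, and it is $U$ because $\gamma<2$.

If the contact is with $P_{-A}$, then $(Z-w)^+=U$ at $\bar x$, and so $\bar x\notin\cC$. By
Lemma \ref{barr}(3), $P_{-A}(x_R)<0\le W_R(x_R)$ for large $R$, a contradiction.

If the contact is with $P_A$, then $(Z+w)^+=U$ at $\bar x$, and so
$\bar x\notin\overline\cC$. Since $P_A(x_R)\ge cK^{-3}$, we reach a contradiction once we show
that $W_R(x_R)\to0$. When $R_\infty>K$ this follows from Proposition \ref{comp}. When
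$R_\infty=K$, let $e=\bar x/K$ and consider the cap $B'_R\cap\{x\cdot e>(1-2\delta)R\}$, with
$\delta$ so small that its closure misses $\overline\cC$. We have $W_R=0$ on the spherical part
of its boundary and $W_R=o(R)$ on the flat part. Sliding translates of $g(-x\cdot e)$ down from
above, we find $W_R\le g((1-\delta)R-x\cdot e)$ in the cap. Hence $W_R(x_R)\to0$, and the claim
is proved.

Thus \eqref{trap} holds with a fixed $A$, and a subsequence of $W_R$ converges to a symmetric
global minimizer $W$. By Lemma \ref{barr}(1), $W-U$ is bounded. The strong maximum principle
gives $W>0$. The blow-down of $W$ is $U$, so $W$ is not one-dimensional. For $N>7$ we add
variables on which $W$ does not depend.
\end{proof}

\section{A monotone solution in dimension eight}

We can now prove our main result.

\begin{theo}\label{thm8}
Let $\beta$ be as in Subsection \ref{assum} and let $N\ge8$. There is a solution of \eqref{eq}
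that satisfies \eqref{dg}, is a global minimizer of $J_1$, and is not one-dimensional. For
$N=8$ it is symmetric and its blow-down is $U$.
\end{theo}

The solutions to which Theorem \ref{limits} will be applied come from the next lemma. Let
$K_1\ge1$ be such that $d(W;0,s)\le\eta/2$ for $s\ge K_1$, and let $K_2=K(\eta/2)$ be given by
Lemma \ref{rigid}(3).

\begin{lemm}\label{cont}
For every $K\ge K_1$ there is $u^K\in\cM_{1/K}$ such that
$$u^K(0)=W(0)/K,\qquad\rho_{u^K}(0)\le1,\qquad\max_{1\le s\le K_2}d(u^K;0,s)=\eta .$$
\end{lemm}

\begin{proof}
Fix $a>0$ so small that $|U_{\pm a}-U|\le\eta/(4K_2)$ in $B_2'$. For small $\ep$, let
$W_\ep=\ep W(\cdot/\ep)$ and define, on $\partial B_2'$,
$$f_\lambda=\begin{cases}W_\ep+\lambda(U_a-W_\ep)^+&\mbox{if }0\le\lambda\le1,\\
W_\ep+\lambda(W_\ep-U_{-a})^+&\mbox{if }-1\le\lambda\le0.\end{cases}$$
Let $V_\pm$ be symmetric minimizers of $J_\ep$ in $B_2'$ with boundary values $f_{\pm1}$. By
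Lemma \ref{order}, $V_-<W_\ep<V_+$ in $B'_2$. As $\ep\to0$, $V_\pm\to U_{\pm a}$ uniformly.

Minimize $J_\ep$ in $Q_L=B'_2\times(-L,L)$, with data $f_{z/L}$ on the lateral boundary and
$V_\pm$ on $\{z=\pm L\}$. By truncation there is a minimizer $u_L$ between $V_-$ and $V_+$, and
the inequalities are strict in $Q_L$. Let $\tilde u_L$ be any such minimizer. Lemma \ref{order},
applied in $B_2'\times(-L,L-s)$, gives $u_L(x,z+s)>\tilde u_L(x,z)$ for $s>0$. Hence $u_L$ is
unique and strictly increasing in $z$. By uniqueness it is symmetric and depends continuously
on $L$. So does the number $z_L$ defined by
$$u_L(0,z_L)=W_\ep(0)=\ep W(0).$$

Step 1. There is $L_0$ such that $|z_L|\le L-2$ for all $L\ge L_0$ and all small $\ep$.

Otherwise, say, $z_L>L-2$ along sequences $L\to\infty$, $\ep\to0$. Then $u_L(x,L+z)$
subconverges to a minimizer $v$ of $J_0$ in $B_2'\times(-\infty,0)$. It is nondecreasing in $z$,
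has lateral data $U_a$, and $v(0,-2)=0$. Its limit as $z\to-\infty$ minimizes $J_0$ in $B'_2$
with data $U_a$, so it equals $U_a$. Thus $v(0,-2)\ge U_a(0)>0$, a contradiction.

If instead $z_L<-L+2$, the limit of $u_L(x,-L+z)$ lies below $U_{-a}$. It therefore vanishes
near $(0,2)$, and $u_L(0,-L+2)=o(\ep)$ by Proposition \ref{comp}. This is again a contradiction.

\smallskip
For $L\ge L_0$ we can now define the continuous function
$$H(L)=\max_{K\ep\le s\le1}d(u_L;z_L,s).$$

Step 2. $H(L_0)>\eta$ for small $\ep$.

Otherwise $u_{L_0}$ subconverges, as $\ep\to0$, to some $v\in\cM_0(Q_{L_0})$, and there is
$\bar z$ with $d(v;\bar z,s)\le\eta$ for all $s\le1$. The function $v$ is positive at the points
$(se_1,\bar z)$, $0<s\le1$. Since $v\ge U_{-a}$, it is also positive in a tube around
$\{e_1\}\times(-L_0,L_0)$. By Lemma \ref{rigid}(1) and the strong maximum principle, $v_z=0$ in
this tube. But the traces of $v$ on $\{z=\pm L_0\}$ are $U_{\pm a}$, which differ near $e_1$.

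\smallskip
Step 3. For fixed small $\ep$, $H(L)<\eta$ if $L$ is large.

Let $L\to\infty$ along a sequence for which $z_L/L\to\lambda$ and $u_L(x,z_L+z)\to u$. Then $u$
is a monotone minimizer with lateral data $f_\lambda$, and $u(0,0)=W_\ep(0)$. If $\lambda>0$, then
$u$ is defined for all $z\le0$. Its limit as $z\to-\infty$ is a minimizer in $B_2'$ with data
$f_\lambda$, which exceeds $W_\ep$ by Lemma \ref{order}. This is impossible, and so is
$\lambda<0$. Hence $\lambda=0$, and both limits of $u$ as $z\to\pm\infty$ are minimizers with the
boundary values of $W_\ep$. By Lemma \ref{order}, $u=W_\ep$. Since $K\ge K_1$, we get
$\limsup_{L\to\infty}H(L)\le\eta/2$.

\smallskip
Step 4. For each small $\ep$, choose $L$ with $H(L)=\eta$. If $1/K_2\le s\le1$, then
$d(u_L;z_L,s)\le\eta/2$ by the choice of $a$. If $K_2K\ep\le s\le1/K_2$, the same bound holds by
Lemma \ref{rigid}(3). So the maximum in $H(L)$ is attained in $[K\ep,K_2K\ep]$. Rescale $u_L$ by
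$K\ep$ at $(0,z_L)$ and let $\ep\to0$. A subsequence converges to the required function $u^K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm8}]
Let $K\to\infty$ along a sequence for which $u^K\to v\in\cM_0$. Then $v\ne U$, $v(0)=0$ and
$\rho_v(0)\le1$. Since $Ku^K(0)=W(0)>0$, Proposition \ref{comp} shows that
$0\in\partial\{v>0\}$. By Lemma \ref{side}, $v$ does not lie on one side of $U$. In particular it
is not a leaf, so it depends on $z$ by Proposition \ref{class}. For large $K$ it follows that
$\partial_zu^K\not\equiv0$, and hence $\partial_zu^K>0$ by the strong maximum principle.

We claim that $\inf_z\rho_{u^K}(z)\ge c>0$ for large $K$. Suppose that $\rho_{u^K}(z_K)\to0$
along a subsequence. By Lemma \ref{rigid}(2), $u^K(x,z_K+z)\to U$. We may assume that the $z_K$
have constant sign. Monotonicity then gives $v\le U$ or $v\ge U$, which has been excluded.

Fix $K$ so large that also $1/(cK)\le\ep_0$. The rescaling of $u^K$ by $c$ satisfies the
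hypotheses of Theorem \ref{limits}. Therefore $u(X)=Ku^K(X/K)$ is a global minimizer of $J_1$
that solves \eqref{eq} and satisfies \eqref{dg} in $\R^8$. By \eqref{decay} its blow-down is $U$,
so it is not one-dimensional. For $N>8$ we take $u(x_1,\dots,x_7,x_N)$.
\end{proof}

\appendix
\section{}

We state here the known facts about minimizers that were used above. For the first proposition
see \cite{AC}, \cite[Chapter 1]{CS} and \cite{AS}; for the gradient bound see also \cite{BCN,LW}.

\begin{prop}\label{comp}
A minimizer of $J_\ep$ in $B(X,s)$, with $0\le\ep\le s$, has its gradient bounded in $B(X,s/2)$
in terms of $s^{-1}\sup u$, $\beta$ and the dimension. Let $u_k$ be locally uniformly bounded
minimizers of $J_{\ep_k}$, with $0\le\ep_k\to0$.
\begin{enumerate}
\item A subsequence converges, locally uniformly and in $H^1_{\rm loc}$, to a minimizer $v$ of $J_0$.
\item On compact subsets of the interior of $\{v=0\}$ we have $u_k=o(\ep_k)$. If $\ep_k=0$, this
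means that $u_k=0$ there for large $k$.
\item If $\ep_k=0$, then near the regular free boundary points of $v$ the free boundaries of $u_k$
are eventually smooth, and the convergence is smooth up to them.
\end{enumerate}
\end{prop}

Assertion (2) combines the nondegeneracy of minimizers at the points of $\{u_k\ge\theta\ep_k\}$
with their exponential decay in $\{u_k<\theta\ep_k\}$.

We also use two standard complements. On a smooth part of the boundary where the data are
uniformly Lipschitz, comparison with harmonic replacements gives uniform H\"older and $H^1$ bounds,
because $0\le\Phi\le1$; the limit then minimizes $J_0$ with the limiting data. Also, a function
independent of $z$ is a minimizer in an infinite cylinder if and only if it is a minimizer in the
cross section.

\begin{prop}[{\cite{W}, \cite[Proposition 1.5]{AS}}]\label{weiss}
For a minimizer $v$ of $J_0$ in dimension $N$, the Weiss energy
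$$s^{-N}\int_{B(0,s)}\big(|\nabla v|^2+\chi_{\{v>0\}}\big)-s^{-N-1}\int_{\partial B(0,s)}v^2$$
is nondecreasing in $s$, and it is constant only if $v$ is homogeneous of degree one. The blow-ups
of $v$ at free boundary points are nonzero homogeneous minimizers of $J_0$. So are the blow-downs
of any nonzero global minimizer of $J_\ep$, $\ep\ge0$.
\end{prop}

\begin{lemm}\label{order}
Let $u_1,u_2$ be minimizers of $J_\ep$ in a bounded Lipschitz domain.
\begin{enumerate}
\item If $\ep>0$, and $u_1\le u_2$, $u_1\not\equiv u_2$ on the boundary, then $u_1<u_2$ inside.
\item If $\ep\ge0$, the domain is a ball, and $u_1\le u_2$ near its boundary, then $u_1\le u_2$ in
the ball.
\end{enumerate}
A global minimizer is the only minimizer in a ball with its own boundary values. If $\ep>0$,
symmetric boundary values in $B'_R$ admit a symmetric minimizer.
\end{lemm}

\begin{proof}
If the boundary values are ordered, $\max\{u_1,u_2\}$ and $\min\{u_1,u_2\}$ are minimizers. For
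$\ep>0$ they are therefore smooth solutions, and the strong maximum principle gives (1) and (2).
For $\ep=0$, (2) is \cite[Proposition 2.3]{DJS}. Uniqueness follows from (2), after extending a
second minimizer by the global one. Finally, the minimizers with given data form a compact set
that is closed under taking minima, and its least element is symmetric.
\end{proof}

Following \cite{AS}, we say that a positive solution of $\Delta u=\beta_\ep(u)$ is
\emph{$\delta$-flat in the direction $\nu$} in $B(Y,R)$ if $u(X)-\nu\cdot(X-Y)$ is at least
$-\delta R$ in $B(Y,R)$, and at most $\delta R$ in $B(Y,R)\cap\{u\ge\theta\ep\}$.

\begin{theo}[{\cite[Theorems 2.1 and 1.4]{AS}}]\label{as}
There are $\bar\delta>0$ and $\varrho\in(0,\frac14)$, depending on $N$, $\beta$ and $\theta$, such
that the following holds.
\begin{enumerate}
\item Let $u$ be $\delta$-flat in the direction $\nu$ in $B(Y,R)$, with
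$\theta\ep\le u(Y)\le\ep$, $\delta\le\bar\delta$ and $\ep<\delta^2R$. Then $u$ is
$\varrho^{1/2}\delta$-flat in $B(Y,\varrho R)$ in a direction $\nu'$ with
$|\nu'-\nu|\le\sqrt2N\delta$.
\item Let $u$ solve \eqref{eq} and be $\delta_k$-flat in the direction $\nu$ in $B(0,R_k)$, where
$\delta_k\to0$ and $R_k\to\infty$. Then $u=g(\nu\cdot X-l)$ for some $l\in\R$.
\end{enumerate}
\end{theo}

\end{document}
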